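# When does quasi-isometry imply commensurability for three-manifold groups?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haïssinsky and Lecuire proved that a finitely generated group quasi-isometric to the fundamental group of a compact three-manifold $M$ is virtually the fundamental group of some three-manifold. We show that this manifold can be taken to be a finite cover of $M$ when $M$ has a non-trivial decomposition into acylindrical pieces that are not all arithmetic. This answers a question of Behrstock and Neumann. The arithmetic exception is necessary: Hecke correspondences produce infinitely many pairwise incommensurable closed manifolds with only hyperbolic pieces and with quasi-isometric fundamental groups. For non-geometric manifolds with empty or toroidal boundary, a Seifert piece also always destroys rigidity.

## 1. Introduction

Call a finitely generated group **rigid** if every finitely generated group quasi-isometric to it is commensurable to it, meaning that the two have isomorphic subgroups of finite index. Unless stated otherwise, three-manifolds are compact, connected, orientable and irreducible, with incompressible (possibly empty) boundary.

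### Known results

Building on Kapovich–Leeb [KL1] and many others, Haïssinsky and Lecuire proved that a finitely generated group quasi-isometric to the fundamental group of any compact three-manifold $M$ is virtually $\pi_1N$ for some compact three-manifold $N$ [HL, Theorem 1.2]. They also obtain commensurability of the individual pieces, but not of the whole groups.

Rigidity is known for a single hyperbolic piece with cusps [Sc] or with geodesic boundary [F, HL]. Haïssinsky and Luo [HLu] recently classified Kleinian groups up to quasi-isometry. Rigidity is also known for certain graphs of surface groups [TT], free groups [SW] and closed hyperbolic manifold groups [MSSW]. For closed non-geometric three-manifolds, [MSSW] obtains virtual isomorphism under the stronger assumption that both groups act geometrically on the same proper space.

The closest result is due to Behrstock and Neumann [BN2]. They classify up to quasi-isometry the *NAH-manifolds*: non-geometric manifolds with empty or toroidal boundary whose pieces are all hyperbolic and not all arithmetic. Using a cusp covering property, they show that quasi-isometric NAH-manifolds are commensurable *provided that their minimal classifying graph is a tree with manifold labels*. They leave the general case as an open question, and single out manifolds with only arithmetic pieces as the essential case outside their theory. Kuzmin [Ku, Question 0.0.6] asks the rigidity question for all cusp-decomposable manifolds.

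### New results

Cut $M$ along its characteristic tori and then along its characteristic annuli [HL, §§4.3–4.4]. Say that $M$ **has acylindrical pieces** if at least one cut is made and every resulting component is either a solid torus or a pared acylindrical manifold other than an $I$-bundle. The components of the second kind are the *pieces*.

By Thurston, each piece has a finite-volume hyperbolic metric with totally geodesic (possibly empty) boundary. Its cusps correspond to the cutting surfaces and the tori of $\partial M$. A piece is *arithmetic* if its geodesic boundary is empty and its group is an arithmetic lattice.

**Theorem A.** *If $M$ has acylindrical pieces, not all arithmetic, then $\pi_1M$ is rigid.*

In particular, quasi-isometric NAH-manifold groups are always commensurable, which answers the question in [BN2]. The condition "not all arithmetic" is automatic when $\chi(M)<0$.

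In the next three statements, $M$ is non-geometric with empty or toroidal boundary, and its pieces are those of the geometric decomposition along tori and Klein bottles. A hyperbolic piece is **congruence** if its group contains a conjugate of a principal congruence subgroup of a Bianchi group.

**Theorem B.** *If every piece of $M$ is a congruence hyperbolic manifold, then the quasi-isometry class of $\pi_1M$ contains infinitely many commensurability classes.*

**Theorem C.** *The same conclusion holds if $M$ has a Seifert piece.*

Failure of rigidity was already known for closed graph manifolds [BN1, N].

The subgroup of $\pi_1M$ preserving the two-colouring of the tree of pieces has index at most two. The corresponding cover has the same pieces up to repetition, only tori as cutting surfaces, and a bipartite dual graph. Applying Theorem A to this cover gives the following.

**Corollary D.** *Exclude the case in which all pieces of $M$ are arithmetic hyperbolic and some piece is not congruence. Then $\pi_1M$ is rigid if and only if all pieces are hyperbolic and at least one is non-arithmetic.*

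For example, glue two hyperbolic knot exteriors along their boundaries in any way. The resulting group is rigid if and only if at least one of the knots is not the figure-eight knot. Indeed, that is the only arithmetic knot [R], and its group is well known to be congruence of level 4.

We do not decide the excluded case completely. Theorem 3.1 gives a sufficient condition for rigidity there, and Section 6 uses it to show that "congruence" cannot be weakened to "arithmetic" in Theorem B.

## 2. Quasi-isometries and pieces

In Sections 2 and 3, $M$ has acylindrical pieces, $G=\pi_1M$, and $Q$ is the group of self-quasi-isometries of $\widetilde M$ modulo bounded distance.

A *wall* is a lift of a characteristic torus, of a solid torus component, or of a cutting annulus not adjacent to a solid torus. Let $T$ be the bipartite tree whose vertices are the lifted pieces $v$ and the walls $y$. Each wall has finite valence in $T$, and $G_y$ is $\mathbb Z$ or $\mathbb Z^2$. Put $V_y=G_y\otimes\mathbb R$.

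The group $G_v$ acts on a copy $\mathbb H_v$ of $\mathbb H^3$. We identify the lifted piece with the convex hull of the limit set minus an invariant family of disjoint horoballs, and denote it by $X_v$. The edges $e=(v,y)$ at $v$ correspond to distinct parabolic points. For each such edge we identify $V_y$ with the group of parabolic translations of $\mathbb H_v$ spanned by $G_e$.

The next proposition collects the known geometric input.

**Proposition 2.1.** *Let $f$ be a self-quasi-isometry of $\widetilde M$. The bounds in (a) and (b) depend only on $M$ and the constants of $f$.*

*(a) The map $f$ induces a type-preserving automorphism of $T$. It sends each piece or wall within bounded Hausdorff distance of its image under this automorphism.*

*(b) On $X_v$, the map $f$ is at bounded distance from a unique isometry $f_v:\mathbb H_v\to\mathbb H_{fv}$. This isometry conjugates $G_v$ to a group commensurable with $G_{fv}$.*

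*(c) If $H$ is a finitely generated group quasi-isometric to $G$, its quasi-action on $\widetilde M$ induces a cocompact action on $T$, and $H_v$ quasi-acts properly and coboundedly on $X_v$.*

*Proof.* For the torus decomposition, (a) is proved in [KL1] when $\chi(M)=0$ and in [HL, §4.3] in general. Thus $f$ restricts to uniform quasi-isometries between the Kleinian groups of the torus decomposition. By [HL, §4.4], these extend to the convex hulls of minimally parabolic uniformisations. Their boundary maps permute the limit sets of the acylindrical pieces and of the cyclic walls, and induce isomorphisms of the dual trees. Each piece or wall is uniformly close to the truncated hull of its limit set. The Morse lemma now gives (a), as in [HL, Proposition 3.22].

The induced map $X_v\to X_{fv}$ coarsely preserves the horospherical boundary. It therefore extends to a quasi-isometry of convex hulls with controlled constants [HL, Theorem 3.18 and Proposition 3.21]. If $G_v$ is a lattice, Schwartz's theorem [Sc] says that the boundary map is a commensurating Möbius map. Otherwise the limit sets are Schottky sets of measure zero, and a quasisymmetry between such sets is Möbius [BKM]. In that case the isometry group of the hull is discrete and contains $G_v$ with finite index [F], so the Möbius map again commensurates. The Morse lemma gives the bound in (b).

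Part (c) follows from (a) and local finiteness of the pieces and walls; see [KL1, Lemma 5.2] and [HL, §4.3]. ∎

Let $e=(v,y)$ be an edge. Conjugation by $f_v$ identifies finite-index subgroups of $G_e$ and $G_{fe}$, so it defines a linear isomorphism
$$D_yf:V_y\to V_{fy}.$$
*This map does not depend on the edge $e$ at $y$.* Indeed, fix $x\in\widetilde M$. By (b), the distance between $f(\lambda x)$ and $(D_yf(\lambda))f(x)$ is bounded as $\lambda$ ranges over a finite-index subgroup of $G_y$. At most one linear map has this property. Both $f_v$ and $D_yf$ are compatible with composition.

Put
$$A_v=\{f_v: f\in Q_v\}\le \operatorname{Isom}(\mathbb H_v).$$
If $A_v$ is discrete, then $[A_v:G_v]<\infty$, because $G_v$ has finite covolume on the convex hull. The argument for the next lemma comes from [BN2].

**Lemma 2.2.** *(a) Suppose that $G_v$ is a lattice and that, for some edge $e$ at $v$, the stabiliser of $e$ in $A_v$ preserves the horospheres at the corresponding point. Then $A_v$ is discrete.*

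*(b) If one $A_v$ is discrete, then all are. This holds if some piece is not arithmetic.*

*Proof.* (a) The $A_v$-orbit of a horoball at $e$ contains at most one horoball at each parabolic point. It is therefore a finite union of $G_v$-orbits, and is locally finite. An element of $A_v$ close to the identity must fix three prescribed horoballs of this family. It fixes their centres and preserves orientation, so it is trivial.

(b) If $v$ has geodesic boundary, $A_v$ is discrete as noted above. If $G_v$ is a non-arithmetic lattice, $A_v$ is discrete by Margulis's commensurator theorem.

Suppose that $A_v$ is discrete and that $w$ is a piece without geodesic boundary sharing a wall $y$ with $v$. Then $y$ covers a torus, so its two edges have the same stabiliser in $Q$. Since $A_v$ is discrete, this stabiliser acts on $V_y$ through a finite group. It thus preserves horospheres in $\mathbb H_w$, and (a) applies. The claim follows by connectedness of $T$. ∎

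## 3. Common finite-index subgroups

Theorem A follows from Lemma 2.2 and the next theorem.

**Theorem 3.1.** *If $M$ has acylindrical pieces and all the groups $A_v$ are discrete, then $G$ is rigid.*

We assemble a common finite-index subgroup from all possible local matchings, taken with suitable multiplicities. This strategy goes back to Leighton [L]; see also [W, SW].

*Proof.* Let $H$ be a finitely generated group quasi-isometric to $G$.

**Step 1: normalising the groups.** The group $H$ is one-ended and acts on $T$ without a fixed point. By [HL, Theorem 1.2], after passing to finite index we may assume that it is the fundamental group of an orientable Haken manifold. Then $H$ is torsion-free, and all abelian subgroups of $G$ and of $H$ are separable [Ha].

By Proposition 2.1(b) and (c), the map $H_v\to A_v$ has finite kernel and finite-index image. We may thus regard $H_v$ as a finite-index subgroup of $A_v$.

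For $e=(v,y)$, both $H_e$ and $G_e$ have finite index in the stabiliser of $e$ in $A_v$. Hence $H_y$ has a finite-index abelian subgroup that fixes every edge $(v,y)$ at $y$ and acts on each $\mathbb H_v$ by translations in $V_y$. There are finitely many orbits of walls. By separability, we may pass to a finite-index normal subgroup of $H$ for which every $H_y$ itself has these properties. We do the same for $G$.

An element $h\in H_y$ gives the same vector of $V_y$ in every piece adjacent to $y$. To see this, suppose that it gives $t$ and $t'$. The powers of $h$ quasi-act with uniform constants. So for all sufficiently divisible $n$, the point $h^nx$ is uniformly close to both $(nt)x$ and $(nt')x$. This forces $t=t'$.

Thus $G_y$ and $H_y$ are commensurable lattices in $V_y$. Both act trivially on the edges at $y$ and have trivial linear part $D_y$.

**Step 2: local matchings.** For $f\in Q$, consider three kinds of data.

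- The *piece map* $s=f_v$, together with its source $v$ and target $fv$.
- The *wall germ* $\sigma$ at $y$, consisting of $D_yf$ and the restriction of $f$ to the edges at $y$.
- The *edge germ* $\tau=(e,fe,D_yf)$ at an edge $e=(v,y)$.

A piece map or wall germ determines an edge germ at each incident edge. The group $G\times H$ acts on these data by $f\mapsto hfg^{-1}$.

The group $F_e=\{D_yf:f\in Q_e\}$ is finite. Since $y$ has finite valence, the group $B_y$ of wall germs at $y$ of elements of $Q_y$ is also finite. Together with $[A_v:G_v]<\infty$ and cocompactness on $T$, this shows that each kind of data has finitely many $(G\times H)$-orbits.

Let $K_s$ be the stabiliser of $s=f_v$ in $G\times H$. Its two projections are isomorphisms onto finite-index subgroups of $G_v$ and $H_{fv}$.

The stabiliser of a wall germ $\sigma$ or edge germ $\tau$ of $f$ at $y$ is all of $G_y\times H_{fy}$. To these germs we attach the smaller group
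$$K_\sigma=K_\tau=\{(\lambda,\lambda')\in G_y\times H_{fy}:\lambda'=D_yf(\lambda)\}.$$
If $s$ has germ $\tau$ at $e$, then the stabiliser of $e$ in $K_s$ is exactly $K_\tau$.

Choose orbit representatives $s$ and $\sigma$, and form the following building blocks.

- For each $s$, take a vertex with group $K_s$ and one half-edge for each $K_s$-orbit of edges at $v$.
- For each $\sigma$, take a vertex with group $K_\sigma$ and one half-edge for each edge at $y$.

Each half-edge carries an edge germ $\tau$ and the group $K_\tau$. Its *type* is the orbit of $\tau$.

**Step 3: balancing the half-edges.** Choose Lebesgue measures on the spaces $V_y$ that are preserved by all maps $D_yf$. This is possible because $B_y$ is finite. Let $a(y)$ be the covolume of $G_y$. For $e=(v,y)$ define
$$L_e=\{f_v:f\in Q_e,\ D_yf=1\},\qquad m(e)=\frac{[L_e:G_y]}{a(y)}.$$
Every lattice $\Lambda\le L_e\cap V_y$ is central in $L_e$ and satisfies $[L_e:\Lambda]=m(e)\operatorname{covol}\Lambda$. In particular, $m$ is $Q$-invariant.

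Let $k(e)$ be the number of elements of $B_y$ with trivial edge germ at $e$. This is also $Q$-invariant. For a wall or edge germ of $f$ at $y$, put
$$b=\operatorname{covol}\big(G_y+(D_yf)^{-1}H_{fy}\big).$$

Fix an edge germ $\tau$ at $e$. The piece maps with germ $\tau$ form a coset $f_vL_e$. Half-edges of type $[\tau]$ on the piece blocks correspond to the orbits of $G_y\times H_{fy}$ on this coset. Their number is therefore
$$[L_e:G_y+(D_yf)^{-1}H_{fy}]=m(e)\,b(\tau).\tag{1}$$
Exactly $k(e)$ wall germs extend $\tau$, and $G_y\times H_{fy}$ fixes each of them. So the wall blocks have $k(e)$ half-edges of type $[\tau]$, all on blocks with $b(\sigma)=b(\tau)$.

Define the $Q$-invariant positive numbers
$$I(v)=\sum_{u\in G\backslash Qv}[A_u:G_u],\qquad J(y)=|B_y|\sum_{x\in G\backslash Qy}a(x).$$
We claim that every edge $e=(v,y)$ satisfies
$$\frac{m(e)}{I(v)}=\frac{k(e)}{J(y)}.\tag{2}$$
Write $y_d$ for the wall of an edge $d$. We compute $S=\sum_{d\in G\backslash Qe}a(y_d)$ in two ways.

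At a piece $u\in Qv$, the edges in $Qe$ form one $A_u$-orbit. Summing over their $G_u$-orbits gives
$$[A_u:G_u]=\sum_d[\operatorname{Stab}_{A_u}(d):G_d]=|F_e|\,m(e)\sum_d a(y_d).$$
Hence $I(v)=|F_e|\,m(e)\,S$.

At a wall $x\in Qy$, the edges in $Qe$ form one $B_x$-orbit, of size $|B_y|/(|F_e|k(e))$. They are pairwise inequivalent under $G$, by Step 1. Hence $J(y)=|F_e|\,k(e)\,S$. This proves (2).

The numbers $1/I(v)$ and $b(\sigma)/J(y)$ are rational, because all the lattices being compared are commensurable. For a suitable positive integer $E$, take $E/I(v)$ copies of each piece block with source $v$, and $Eb(\sigma)/J(y)$ copies of each wall block with source $y$. By (1) and (2), every type of half-edge now occurs equally often on piece blocks and on wall blocks.

**Step 4: gluing.** Match the half-edges of piece blocks with half-edges of wall blocks of the same type. For a matched pair with germs $\tau$ and $\tau'$, choose $\gamma\in G\times H$ with $\gamma\tau=\tau'$, and identify $K_\tau$ with $K_{\tau'}$ by conjugation by $\gamma$. Let $K$ be the fundamental group of a component of the resulting finite graph of groups, and let $T_K$ be its Bass–Serre tree.

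The inclusions of the vertex groups and the elements $\gamma$ define a homomorphism $K\to G\times H$. Taking sources and targets defines two maps $T_K\to T$, equivariant for its two components. By construction, both are bijective on the edges at every vertex, so both are isomorphisms.

The kernel of $K\to G$ therefore acts trivially on $T_K$. It lies in a vertex group $K_s$, on which the projection is injective, so it is trivial. The image acts cocompactly on $T$ and contains a finite-index subgroup of some $G_v$. It thus has finite index in $G$. The same argument applies to $K\to H$. ∎

## 4. Hecke correspondences: proof of Theorem B

### A gluing lemma

We build quasi-isometries one piece at a time, as in [BN1, BN2]. Let $N$ and $M$ be cut along disjoint incompressible tori, each with a fixed flat structure. Their universal covers are trees of *chambers* joined along *planes*. Each plane $\Pi$ is an affine space over $V_\Pi=\operatorname{Stab}(\Pi)\otimes\mathbb R$.

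A *$C$-chamber map* is a $(C,C)$-quasi-isometry $\varphi$ from a chamber of $\widetilde N$ to a chamber of $\widetilde M$, together with a bijection $\Pi\mapsto\varphi\Pi$ between their planes. We require $\varphi$ to be within distance $C$ of an affine isomorphism $\Pi\to\varphi\Pi$ on each plane. The *germ* of $\varphi$ at $\Pi$ consists of $\varphi\Pi$ and the linear part $V_\Pi\to V_{\varphi\Pi}$.

**Lemma 4.1.** *Let $\mathcal S$ be a non-empty family of $C$-chamber maps, closed under postcomposition with $\pi_1M$. Suppose that for each $\varphi\in\mathcal S$ and each plane $\Pi$ of its domain, some $\psi\in\mathcal S$ maps the chamber across $\Pi$ to the chamber across $\varphi\Pi$ and has the same germ at $\Pi$. Then $\pi_1N$ and $\pi_1M$ are quasi-isometric.*

*Proof.* Start with one member of $\mathcal S$ and extend outwards through the tree of chambers. At each step, postcompose $\psi$ with an element of $\operatorname{Stab}(\varphi\Pi)$ so that the two affine maps differ by a translation of uniformly bounded length.

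The chosen maps induce an isomorphism of the trees of chambers. Maps on adjacent chambers are uniformly close on their common plane, and so are their quasi-inverses. By compactness, two points at distance at most one are joined by a chain of boundedly many steps, each of bounded length within one chamber. The assembled map and its assembled quasi-inverse are therefore coarsely Lipschitz. ∎

### The arithmetic

Let $M$ be as in Theorem B. Passing to the cover described in the introduction, we colour the pieces black and white so that every cutting torus joins different colours. We take all gluing maps to be affine.

Write the interior of a piece $P$ as $\mathbb H^3/\Gamma$, where
$$\Gamma(n)\le\Gamma\le \mathrm{PGL}_2(k).$$
Here $k$ is an imaginary quadratic field with ring of integers $\mathcal O$, and $\Gamma(n)$ is the image of $\ker(\mathrm{SL}_2(\mathcal O)\to \mathrm{SL}_2(\mathcal O/n))$. The parabolic points form $\mathbb P^1(k)$. Choose one $n$ that works for all pieces and is divisible by the discriminants of all their fields.

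Let $p\equiv-1\pmod n$ be a large prime, and put
$$\mu=-p,\qquad q=p^2.$$
Then $\mu\equiv1\pmod n$. The quadratic character of an imaginary quadratic field is odd, so $p$ is inert in every $k$ and $\mathcal O/p=\mathbb F_q$. Let $\rho:\mathbb P^1(k)\to\mathbb P^1(\mathbb F_q)$ be reduction.

Define
$$\mathcal H=\{h\in M_2(\mathcal O):\det h=\mu,\ h\equiv 1 \bmod n\}.$$
The reduction of $h\in\mathcal H$ modulo $p$ has rank one. Let $\ell(h)\in\mathbb P^1(\mathbb F_q)$ be its kernel.

**Lemma 4.2.** *Every line in $\mathbb F_q^2$ is $\ell(h)$ for some $h\in\mathcal H$. For $h\in\mathcal H$ and $c\in\mathbb P^1(k)$, there is $\gamma\in\Gamma(n)$ such that $\gamma h$ fixes $c$ and acts by conjugation on the parabolic translations at $c$ as the scalar*
$$\mu\ \text{ if }\ \ell(h)=\rho(c),\qquad \mu^{-1}\ \text{ otherwise}.$$

*Proof.* Fix $c$ and a line $\ell\subset\mathbb F_q^2$. Regard $c$ as a line in $k^2$. Since $\mathcal O$ is a Dedekind domain, $I=c\cap\mathcal O^2$ has a direct complement $J$ in $\mathcal O^2$.

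If $\ell=\rho(c)$, let $h_0$ act as $\mu$ on $I$ and as $1$ on $J$.

If $\ell\ne\rho(c)$, choose $J$ with reduction $\ell$. This is possible because the complements are the graphs of homomorphisms $J\to I$, and every homomorphism $J/pJ\to I/pI$ lifts. Let $h_0$ act as $1$ on $I$ and as $\mu$ on $J$.

In both cases $h_0\in\mathcal H$, $\ell(h_0)=\ell$, and $h_0$ fixes $c$ with the stated scalar. Now let $h\in\mathcal H$ have $\ell(h)=\ell$. The adjugate of $h$ has image $\ell$ modulo $p$, so $h_0h^{-1}=h_0\operatorname{adj}(h)/\mu$ is integral. It has determinant one and is congruent to the identity modulo $n$. Take $\gamma=h_0h^{-1}$. ∎

These scalars are rational, so they commute with every gluing map.

For large $p$, the finitely generated group $\Gamma$ lies in $\mathrm{PGL}_2(\mathcal O_{(p)})$. Let $\Gamma[p]$ be the kernel of its reduction modulo $p$, and let $\widehat P\to P$ be the corresponding cover, of degree $d_P$.

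Again for large $p$, every cusp group $\Lambda\le\Gamma$ satisfies $\Lambda\cap\Gamma[p]=p\Lambda$. Indeed, each of the finitely many cusp groups, up to conjugacy, is conjugate by a matrix over $k$ to a lattice of translations $L\subset k$. For large $p$ that matrix is invertible over $\mathcal O_{(p)}$, and $L\otimes\mathbb Z_{(p)}=\mathcal O_{(p)}$. Thus $\widehat P$ has $d_P/q$ boundary tori above each boundary torus of $P$.

Fix $\ell_0\in\mathbb P^1(\mathbb F_q)$, and call a parabolic point $c$ **marked** if $\rho(c)=\ell_0$. The marking descends to the boundary tori of $\widehat P$. The group $\Gamma$ contains the elementary matrices with off-diagonal entry in $n\mathcal O$, so it is transitive on $\mathbb P^1(\mathbb F_q)$. Hence exactly a fraction $1/(q+1)$ of the tori above each boundary torus of $P$ are marked.

### The new manifold

Let $E$ be a common multiple of the numbers $q(q+1)d_P$. Take:

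- for each black piece $P$, $\;E/d_P$ copies of $\widehat P$;
- for each white piece $P$, $\;\dfrac{Eq}{(q+1)d_P}$ copies of $\widehat P$ and $\dfrac{E}{q(q+1)}$ copies of $P$.

Markings are used only on black pieces. Above a cutting torus of $M$ with group $\Lambda$, the boundary tori match in number as shown, and we glue them by affine maps.

| Black side | White side | Number on each side | Gluing on $\pi_1$ |
|---|---|---|---|
| unmarked tori | tori in copies of $\widehat P$ | $E/(q+1)$ | $\mathrm{id}:p\Lambda\to p\Lambda$ |
| marked tori | tori in copies of $P$ | $E/(q(q+1))$ | $\mu^{-1}:p\Lambda\to\Lambda$ |

Tori above $\partial M$ are left free. Let $N_p$ be a component of the result. It is orientable, and its geometric pieces are the ones just glued.

**Claim 1.** *$\pi_1N_p$ is quasi-isometric to $\pi_1M$.*

For each piece $P$, fix a chamber $X_P\subset\mathbb H^3$ of $\widetilde M$ with stabiliser $\Gamma$. For each line $\ell$, choose $h_\ell\in\mathcal H$ with kernel $\ell$.

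The matrix $h_\ell$ commensurates $\Gamma$. So $h_\ell X_P$ and $X_P$ are horoball complements invariant under a common lattice. Following $h_\ell$ by an equivariant adjustment of heights in the cusps gives a bi-Lipschitz map $\varphi_\ell:X_P\to X_P$. It is affine on each horosphere, with linear part given by conjugation by $h_\ell$. By Lemma 4.2 it preserves every $\Gamma$-orbit of parabolic points, so it permutes the cutting planes.

For each chamber $X$ of $\widetilde N_p$, choose a lift $j_X:X\to X_P$ of the identification of its quotient with $\widehat P$ or $P$. Let $\mathcal S$ consist of the following maps, for all $g\in\pi_1M$:

- $g\varphi_\ell j_X$ with $\ell\neq\ell_0$, if $X$ is black;
- $g\varphi_\ell j_X$ with $\ell$ arbitrary, if $X$ covers a white $\widehat P$;
- $gj_X$, if $X$ covers a white $P$.

There are finitely many maps $\varphi_\ell$, so the constants are uniform.

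Let $\Pi$ be a plane of $\widetilde N_p$ with black chamber $X$. Call the germs at $\Pi$ of the maps $gj_X$ the *reference germs*. By Lemma 4.2, each germ of $\mathcal S$ at $\Pi$ is a scalar multiple of a reference germ.

If $\Pi$ is unmarked, the scalars available on each side are exactly $\mu$ and $\mu^{-1}$. If $\Pi$ is marked, the only scalar on the black side is $\mu^{-1}$, because $\ell\ne\ell_0$. The only scalar on the white side is then also $\mu^{-1}$, because of the gluing map.

Each available scalar occurs with every reference germ, by invariance under $\pi_1M$. All the maps preserve colours. Lemma 4.1 therefore applies and proves Claim 1.

**Claim 2.** *The groups $\pi_1N_p$ lie in infinitely many commensurability classes.*

Let $r$ be the total volume of the white pieces divided by that of the black pieces. This ratio is unchanged in finite covers. An isomorphism of fundamental groups preserves the tree of pieces, and hence its two-colouring up to interchange. It preserves the volumes of the pieces by Mostow–Prasad rigidity. So $\{r,1/r\}$ is a commensurability invariant.

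Suppose that the pieces of $N_p$ above a black piece $P$ have total degree $x$. Count tori above a cutting torus of $P$. The total degree above the adjacent white piece must be
$$x\left(\frac q{q+1}+\frac1{q(q+1)}\right)=x\,\frac{q^2+1}{q^2+q}.$$
Since $M$ is connected, $x$ is the same for all black pieces. Therefore
$$r(N_p)=\frac{p^4+1}{p^4+p^2}\;r(M).$$
Dirichlet's theorem provides infinitely many admissible primes $p$, and these give infinitely many values. This proves Claim 2 and Theorem B. ∎

## 5. Seifert pieces: proof of Theorem C

After passing to a finite cover, we may assume that the dual graph is bipartite and that every Seifert piece is a product $Z=\Sigma_Z\times S^1$, with $\Sigma_Z$ orientable of positive genus. See [KL2, Lemma 2.1] and [HL, Propositions 5.4 and 5.5]. These properties persist in finite covers. Put $\chi_Z=|\chi(\Sigma_Z)|$. We call $M$ *mixed* if it also has a hyperbolic piece. Otherwise it is a graph manifold.

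### A commensurability invariant

We define a *gauge* on $M$, and a width $w_Z(t)$ for each cutting torus $t$ of a Seifert piece $Z$.

- If $M$ is mixed, a gauge is a choice of disjoint embedded horospherical cusp neighbourhoods in the hyperbolic pieces. If $t$ joins $Z$ to a hyperbolic piece, it inherits a flat metric, and $w_Z(t)$ is its area divided by the length of the fibre of $Z$. Otherwise $w_Z(t)=0$.
- If $M$ is a graph manifold, a gauge is a positive function $f$ on the pieces. If $t$ joins $Z$ to $W$, and their fibres have intersection number $i(t)>0$ in $t$, then $w_Z(t)=f(W)/i(t)$.

Set
$$\omega(Z)=\frac1{\chi_Z}\sum_t w_Z(t).$$
We ignore pieces with $\omega(Z)=0$, a condition independent of the gauge.

A gauge lifts to any finite cover. In the graph case, the lift is $f$ multiplied by the covering degree on fibres.

Fix a gauge on $M$ and an arbitrary gauge on a finite cover. Let $Z'\to Z$ have degree $a$ on fibres and $b$ on bases. Let $t'\subset\partial Z'$ cover $t$ with degree $d(t')$. Let $s(t')$ be the linear scale of the gauge upstairs relative to the lifted gauge, measured on the side of $t'$ opposite to $Z'$. In both cases,
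$$w_{Z'}(t')=s(t')\,d(t')\,w_Z(t)/a .$$
In the graph case this uses $i(t')=aa'i(t)/d(t')$, where $a'$ is the fibre degree on the opposite side. Since $\chi_{Z'}=b\chi_Z$ and $\deg Z'=ab$, we get
$$\deg(Z')\,\omega(Z')=\frac1{\chi_Z}\sum_{t'\subset\partial Z'}s(t')\,d(t')\,w_Z(t).\tag{3}$$
In particular, $\omega(Z')=\omega(Z)$ for the lifted gauge.

Define $\kappa(M)>0$ as a supremum over all finite covers and all gauges on them. In the mixed case it is the supremum of $\min\omega$, and in the graph case that of $\min\omega/\max\omega$.

Since gauges lift, $\kappa$ is unchanged in finite covers. An isomorphism of fundamental groups preserves the pieces, the fibres and the numbers $\chi_Z$ [J], as well as the hyperbolic structures. So $\kappa$ is a commensurability invariant of $\pi_1M$.

It now suffices to find manifolds $M_g$, with fundamental groups quasi-isometric to $\pi_1M$, such that $\kappa(M_g)\to0$.

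### Graph manifolds

Colour a piece according to whether it meets $\partial M$. By [BN1, Theorem 3.2], two non-geometric graph manifolds have quasi-isometric groups if their coloured Bass–Serre trees are isomorphic.

Choose a vertex $u$ of the dual graph of $M$. Add a twin $u^*$ of the same colour, with a copy of each edge at $u$. Build a graph manifold $M_g$ on this coloured graph from product pieces, using gluings that interchange base and fibre directions. Give the base at $u^*$ genus $g\geq 2$ and all other bases genus two. Each adjacent type occurs infinitely often at every vertex of the Bass–Serre tree, so the coloured trees of $M_g$ and $M$ are isomorphic.

Use the gauge $f=1$ on $M_g$, and consider any gauge on a finite cover. Sum (3) over all $Z'$ above a piece $Z$. On the right, a torus joining $Z$ to $W$ contributes
$$\chi_Z^{-1}\sum_{W'\to W}s(W')\deg W',$$
and the sum here depends only on $W$. The degree-weighted means of $\omega$ above $u^*$ and above $u$ therefore have ratio $\chi_u/\chi_{u^*}$. Thus $\kappa(M_g)\le\chi_u/\chi_{u^*}\to0$.

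### Mixed manifolds

Let $S_g$ be the oriented surface of genus $g$ with one boundary circle, parametrised by $\mathbb R/\mathbb Z$. The next lemma is a variant of [BN1, Theorem 1.3].

**Lemma 5.1.** *For every $g\geq1$ there is a quasi-isometry $\widetilde S_1\to\widetilde S_g$ that induces a bijection of boundary lines and is uniformly close to a translation on each of them, in the lifted parametrisations.*

*Proof.* The surface $S_g$ is the thickening of a trivalent ribbon graph with $6g-3$ edges. So $\widetilde S_g$ is a thickening of the planar trivalent tree $Y$. Its boundary lines follow the faces of $Y$, with period $6\lambda$, where $\lambda=2g-1$. It suffices to find a quasi-isometry of $Y$ that permutes the oriented faces and stretches each by the factor $\lambda$, up to a uniform additive error.

View $Y$ as two rooted binary trees with their roots joined. In each half, label the vertices by words in $\{0,1\}$. Choose two finite full binary trees with $m=4\lambda$ leaves each, listed lexicographically as $u_1,\dots,u_m$ and $u'_1,\dots,u'_m$, such that
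$$u_1=00,\quad u_m=11,\qquad u'_1=0^{2\lambda},\quad u'_m=1^{2\lambda}.$$
For the second tree, take the smallest one with these extreme leaves. For the first, attach a tree with $m-3$ leaves at the vertex $01$.

The concatenations of the $u_i$ are coarsely dense in each half, as are those of the $u'_i$. The substitution $u_i\mapsto u'_i$ is a bi-Lipschitz bijection between these sets. Applied in both halves, it defines a quasi-isometry of $Y$.

Every face within one half has the two ends $Wu_iu_m^\infty$ and $Wu_{i+1}u_1^\infty$, for a unique concatenation $W$ and index $i<m$. It is sent to the face given by the same expression with primes. Outside a segment of uniformly bounded length, each step of length $2$ along this face becomes a step of length $2\lambda$. The same holds for the two faces through the central edge. ∎

Choose a Seifert piece $Z$ adjacent to a hyperbolic piece, and a copy of $S_1$ in the interior of $\Sigma_Z$. Form $M_g$ by replacing $S_1\times S^1$ with $S_g\times S^1$. Call the new Seifert piece $Z_g$.

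Cut $M$ and $M_g$ along the single torus $\partial S_1\times S^1$. On the chambers over their common part, use covering isomorphisms. On the other chambers, use the map of Lemma 5.1 times the identity, composed with deck transformations. All linear parts are the identity, so Lemma 4.1 shows that $\pi_1M_g$ is quasi-isometric to $\pi_1M$.

Fix a gauge on $M$, which is also a gauge on $M_g$. Consider any gauge on a cover of $M_g$ of degree $D$. In the following sums, $t'$ ranges over the tori that join a piece above $Z_g$ to a hyperbolic piece. The volume of a cusp neighbourhood is half the area of its boundary, and the hyperbolic pieces of $M_g$ do not depend on $g$. Hence
$$\sum s(t')^2d(t')\le CD,\qquad \sum d(t')\le CD,$$
with $C$ independent of $g$ and of the cover. By Cauchy–Schwarz, $\sum s(t')d(t')\le CD$.

Summing (3) over the pieces above $Z_g$ shows that one of them has $\omega\le C'/\chi_{Z_g}$, with $C'$ independent of $g$ and of the cover. Thus $\kappa(M_g)\to0$. This proves Theorem C. ∎

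## 6. A rigid manifold with only arithmetic pieces

**Proposition 6.1.** *There is a non-geometric manifold with toroidal boundary whose pieces are all arithmetic hyperbolic and whose fundamental group is rigid.*

*Proof.* By the existence of cuspidal cohomology [GS], some Bianchi group $\mathrm{PSL}_2(\mathcal O)$ has a torsion-free finite-index subgroup $\Gamma_0$ with an epimorphism $\theta:\Gamma_0\to\mathbb Z$ that kills all parabolics. For a prime $j$, put $\Gamma_j=\theta^{-1}(j\mathbb Z)$. Let $M$ be the double of the truncated manifold $\mathbb H^3/\Gamma_j$ along the single torus corresponding to $\infty$.

Let $v$ be a piece with $G_v=\Gamma_j$. The group $A_v$ preserves the set of edges at $v$, which is the orbit $\Gamma_j\cdot\infty$. By Lemma 2.2(b) and Theorem 3.1, it suffices to show that $A_v$ is discrete for large $j$.

Suppose it is not. By Lemma 2.2(a), after squaring an element if necessary, $A_v$ contains a map $z\mapsto\alpha z+\beta$ with $\alpha\in k$ and $|\alpha|\ne1$. The ring $R=\mathcal O[\alpha,\alpha^{-1}]$ is a ring of $S$-integers with $S$ containing a finite place. Conjugating the cusp group by powers of this map shows that $A_v$ contains the translations by a non-zero ideal of $R$.

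Now conjugate by an element of $\Gamma_j$ that moves $\infty$. In a suitable basis of $k^2$, the group $A_v$ then contains both the upper and the lower elementary matrices over a non-zero ideal of $R$. These generate a finite-index subgroup of $\mathrm{SL}_2(R)$ [V], and every such subgroup is a congruence subgroup [Se]. So $A_v$ contains some $\Gamma(n)$.

Every element of $\Gamma(n)\cap\Gamma_0$ therefore sends $\infty$ into $\Gamma_j\cdot\infty$. Since $\theta$ kills the stabiliser of $\infty$, we get $\Gamma(n)\cap\Gamma_0\le\Gamma_j$. The congruence closure of $\Gamma_0$ thus has $\mathbb Z/j$ as a continuous quotient. But this closure is an open subgroup of $\mathrm{SL}_2(\widehat{\mathcal O})/\{\pm1\}$, so it has finite abelianisation. This is a contradiction for large $j$. ∎
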